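\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\leg}[2]{\big(\tfrac{#1}{#2}\big)}

\begin{document}
\title{Multiplicity One Fails for Infinitely Many Prime Levels}
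\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that there are infinitely many primes $p$ for which the Hecke algebra of $J_0(p)$ is not Gorenstein and multiplicity one fails modulo $2$. By the same method we prove that infinitely many real quadratic fields have $3$-class group of order exactly $3$. Both results are unconditional.
\end{abstract}

\noindent\textbf{Key words.} multiplicity one, Hecke algebra, Gorenstein ring, cubic field, class group

\section{Introduction}
Let $p$ be a prime, let $J_0(p)$ be the Jacobian of the modular curve $X_0(p)$, and let $\T$ be its ring of Hecke operators. A maximal ideal $\m\subset\T$ has \emph{multiplicity one} if $J_0(p)[\m]$ has dimension $2$ over $\T/\m$. This paper answers the following question.

\begin{question}\label{q:main}
Are there infinitely many primes $p$ such that multiplicity one fails for some maximal ideal of $\T$?
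\end{question}

Multiplicity one at $\m$ implies that the completion $\T_\m$ is a Gorenstein ring and that the $\m$-adic Tate module is free over it. These properties are basic tools in the study of congruences between modular forms.

We first recall what is known. Mazur \cite{Maz77} proved multiplicity one in prime level for all $\m$, except for the ordinary non-Eisenstein ideals of residue characteristic $2$. Buzzard \cite{Buz01} reduced the exceptions to those where the residual Galois representation $\rho_\m$ is scalar on a decomposition group at $2$. Kilford \cite{Kil02} then found by computation that $\T$ is not Gorenstein for $p=431$, $503$ and $2089$. Wiese \cite{Wie07} explained these examples: multiplicity one fails when $\rho_\m$ comes from weight one and the Frobenius at the residue characteristic is scalar. Many more examples, in various levels and weights, are computed in \cite{KW08}.

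What remains is a question about number fields. One needs infinitely many irreducible two-dimensional representations in characteristic $2$ that are scalar at $2$ and have \emph{prime} conductor. The smallest candidates come from cubic fields of prime discriminant in which $2$ splits completely. Sieve methods give cubic fields whose discriminant has few prime factors, see Belabas--Fouvry \cite{BF99} and Taniguchi--Thorne \cite{TT20}. The latter reach three prime factors, and the parity problem prevents such sieves from reaching one. To our knowledge, only finitely many prime levels with a failure of multiplicity one were known.

We answer Question \ref{q:main} affirmatively.

\begin{theorem}\label{thm:main}
There are infinitely many primes $p\equiv 1\pmod 8$ for which $\T$ has a maximal ideal $\m$ of residue characteristic $2$ such that $\T_\m$ is not Gorenstein and
$$\dim_{\T/\m}J_0(p)[\m]>2.$$
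\end{theorem}

The Galois representations are supplied by the next theorem.

\begin{theorem}\label{thm:cubic}
There are infinitely many primes $p\equiv1\pmod 8$ for which there is a totally real cubic field of discriminant $p$ in which $2$ splits completely.
\end{theorem}

Our method also applies to class groups. The Cohen--Lenstra heuristics \cite{CL84} predict that the Sylow $3$-subgroup of the class group is $\Z/3\Z$ for about $14\%$ of real quadratic fields. This subgroup is trivial for a positive proportion of them by Davenport--Heilbronn \cite{DH71}, and it is non-trivial for infinitely many by Honda \cite{Hon68}. Constructions such as Honda's only bound the group from below. We obtain the matching upper bound.

\begin{theorem}\label{thm:class}
There are infinitely many real quadratic fields whose class number is divisible by $3$ and not by $9$.
\end{theorem}

The proofs have two parts.
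\begin{itemize}
\item
We study the numbers $n=\ell^3-27u^2$, where $\ell$ is prime. Suppose that a property of $n$ is implied by the non-vanishing of the $n$-th coefficient of a modular form modulo a prime power. The Propagation Lemma \ref{lem:prop} starts from one pair $(\ell_0,u_0)$ at which this coefficient is non-zero. It gives a Frobenius class in a fixed number field such that every prime $\ell$ in the class belongs to such a pair, and the new pair is congruent to $(\ell_0,u_0)$ to a prescribed modulus.

\item
The number $4n$ is the discriminant of $X^3-\ell X-2u$. Congruences on $(\ell,u)$ force this polynomial to be irreducible and determine its splitting at $2$. Starting from Kilford's level $2089=13^3-27\cdot2^2$ we obtain Theorem \ref{thm:cubic}. Starting from $2213=17^3-27\cdot10^2$ we obtain Theorem \ref{thm:class}.
\end{itemize}

Several ingredients are due to others. The use of a parity count to find values of a quadratic polynomial that are a prime times a square goes back to Bouniakowsky and Liouville, see \cite{Dic20}. Hartung \cite{Har74} proved indivisibility of class numbers by summing them along a quadratic polynomial. Ono and Skinner \cite{OS98} multiplied a form of half-integral weight by a theta series, and then used the Chebotarev density theorem as in Serre \cite{Ser76} to pass from one non-zero coefficient to many. Ono \cite{Ono99} used Cohen's Eisenstein series and the $p$-adic class number formula to study real quadratic fields. Our contribution is to carry out such an argument on the coefficients indexed by cubes of primes, where every relevant term comes with a cubic polynomial whose local behavior we control. The deduction of Theorem \ref{thm:main} from Theorem \ref{thm:cubic} follows Wiese \cite{Wie07}.

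In section \ref{sec:prop} we prove the Propagation Lemma, and a second lemma which ensures that it produces new fields. In section \ref{sec:cubic} we prove Theorems \ref{thm:cubic} and \ref{thm:class}. In section \ref{sec:main} we prove Theorem \ref{thm:main}.

\section{Notations}
\noindent
$S$: a finite set of primes containing $2$ and $3$\\
$S$-number: a positive integer all of whose prime factors lie in $S$\\
$\Q_S$: the maximal extension of $\Q$ unramified at all primes outside $S$\\
$\Frob_\ell$: an arithmetic Frobenius element at the prime $\ell$\\
$\sigma_k(n)$: the sum of the $k$-th powers of the positive divisors of $n$, with $\sigma=\sigma_1$\\
$\chi_d$, $h(d)$, $\varepsilon_d$: the character, class number and fundamental unit of the real quadratic field $\Q(\sqrt d)$\\
$v_3$: the $3$-adic valuation, with $v_3(3)=1$\\
$M_k(\Gamma_1(N))$: holomorphic modular forms of weight $k$, in the sense of \cite{Shi73} when $k\in\frac12+\Z$\\
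$c(n)$: the $n$-th Fourier coefficient of a form, with $c(n)=0$ for $n<0$

\section{Propagation of a Single Coefficient}\label{sec:prop}
We use three standard facts on modular forms, see \cite{Shi73,SS77}.
\begin{enumerate}
\item If $\sum c(n)q^n\in M_k(\Gamma_1(N))$, then the sum restricted to a set of residue classes modulo $t$ lies in $M_k(\Gamma_1(Nt^2))$.
\item The series $\Theta_{a,M}=\sum_{u\equiv a \bmod M}q^{27u^2}$ lies in $M_{1/2}(\Gamma_1(108M^2))$.
\item The product of two forms of half-integral weight on $\Gamma_1(N)$, where $4\mid N$, is a form of integral weight on $\Gamma_1(N)$.
\end{enumerate}
The following consequence of Deligne's theorem is well known, compare \cite{Ser76}.

\begin{lemma}\label{lem:frob}
Let $N$ be an $S$-number, let $R$ be a power of a prime $r\in S$, and let $w\ge2$ and $j\ge1$ be integers. Suppose that $\sum b(n)q^n\in M_w(\Gamma_1(N))$ has coefficients in $\Z_{(r)}$. Then there is a finite Galois extension $L\subset\Q_S$ of $\Q$ such that, for primes $\ell\notin S$, the residue of $b(\ell^j)$ modulo $R$ depends only on the conjugacy class of $\Frob_\ell$ in $\Gal(L/\Q)$.
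\end{lemma}
\begin{proof}
Write the form as a finite sum of forms $g_i$ with algebraic coefficients, each an eigenvector of the operators $T_\ell$ and $\langle\ell\rangle$ for all $\ell\notin S$. Fix an embedding $\overline\Q\subset\overline\Q_r$. Each $g_i$ has a continuous representation
$$\rho_i:\Gal(\Q_S/\Q)\to\GL_2(\overline\Q_r)$$
for which the characteristic polynomial of $\Frob_\ell$ is the Hecke polynomial of $g_i$ at $\ell$. For cusp forms this is Deligne's theorem \cite[Th\'eor\`eme 6.1]{DS74}, and for Eisenstein series $\rho_i$ is a sum of two characters.

Let $\gamma_i$ be the coefficient of $q$ in $g_i$. The Hecke recursion gives $b(\ell^j)=\beta(\Frob_\ell)$, where
$$\beta=\sum_i\gamma_i\tr\Sym^j\rho_i.$$
Since $\beta$ is a continuous class function on a profinite group, its reduction modulo $R\overline\Z_r$ factors through a finite quotient.
\end{proof}

\subsection{From One Pair to a Frobenius Class}
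\begin{definition}[Test Form]\label{def:test}
Let $R$ be a power of a prime $r\in S$. A \emph{test form for $(S,R)$} is a form $f=\sum c(n)q^n\in M_{k+1/2}(\Gamma_1(N))$, where $k\ge1$ is an integer and $N$ is an $S$-number divisible by $4$, with the following two properties.
\begin{enumerate}
\item All $c(n)$ lie in $\Z_{(r)}$.
\item There are polynomials $\lambda_1,\lambda_{-1}\in\Z[X]$ such that, for every prime $\ell\notin S$ and every $m\ge1$ prime to $\ell$,
\begin{equation}\label{eqn:rec}
c(\ell^2m)\equiv\lambda_e(\ell)\,c(m)\pmod R,\qquad\text{where } e=\leg m\ell.
\end{equation}
\end{enumerate}
\end{definition}

\begin{lemma}[Propagation Lemma]\label{lem:prop}
Let $f=\sum c(n)q^n$ be a test form for $(S,R)$, and let $M$ be an $S$-number. Suppose that a prime $\ell_0\notin S$ and an integer $u_0$ satisfy
$$\ell_0\nmid u_0,\qquad c(\ell_0^3-27u_0^2)\not\equiv0\pmod R.$$
Then there is a finite Galois extension $L\subset\Q_S$ of $\Q$ with the following property. If $\ell\notin S$ is a prime and $\Frob_\ell$ is conjugate to $\Frob_{\ell_0}$ in $\Gal(L/\Q)$, then $\ell\equiv\ell_0\pmod M$, and there is an integer $u$ with
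\begin{equation}\label{eqn:output}
u\equiv u_0\pmod M,\qquad \ell\nmid u,\qquad c(\ell^3-27u^2)\not\equiv0\pmod R.
\end{equation}
\end{lemma}
\begin{proof}
We may replace $M$ by any $S$-number that is a multiple of it. So we assume that $3R\mid M$ and $M>2\ell_0^{3/2}$. The hypotheses give $0<27u_0^2\le\ell_0^3$. Hence $u_0\not\equiv0\pmod M$, and $u_0$ is the only integer $u\equiv u_0\pmod M$ with $27u^2\le\ell_0^3$.

For a prime $\ell\notin S$ with $\ell\equiv\ell_0\pmod M$, define the finite sum
$$\Sigma(\ell)=\sum_{\substack{u\equiv u_0\bmod M\\ \ell\,\nmid\, u}}c(\ell^3-27u^2).$$
By the choice of $M$,
\begin{equation}\label{eqn:seed}
\Sigma(\ell_0)=c(\ell_0^3-27u_0^2)\not\equiv0\pmod R.
\end{equation}

Next we express $\Sigma(\ell)$ through forms of integral weight. Choose $t_0$ with $\ell_0t_0\equiv u_0\pmod M$, and write
$$\Theta_{u_0,M}\cdot f=\sum b(n)q^n,\qquad \Theta_{t_0,M}\cdot f=\sum b'(n)q^n.$$
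Both forms have weight $k+1$, level an $S$-number, and coefficients in $\Z_{(r)}$. The coefficient $b(\ell^3)$ is the sum $\Sigma(\ell)$ with the condition $\ell\nmid u$ removed. The extra terms have $u=\ell t$ with $t\equiv t_0\pmod M$, so
$$b(\ell^3)-\Sigma(\ell)=\sum_{t\equiv t_0\bmod M}c\big(\ell^2(\ell-27t^2)\big).$$
Here $t\ne0$, because $t_0\not\equiv0\pmod M$. Only terms with $27t^2\le\ell$ contribute, and these have $\ell\nmid t$. For such a term $m=\ell-27t^2$ is positive and prime to $\ell$, and
$$\leg m\ell=\leg{-3}\ell=\leg{-3}{\ell_0}.$$
Denote this sign by $e$. Since $\ell\equiv\ell_0\pmod R$, the relation \eqref{eqn:rec} gives
\begin{equation}\label{eqn:sigma}
\Sigma(\ell)\equiv b(\ell^3)-\lambda_e(\ell_0)\,b'(\ell)\pmod R.
\end{equation}

Finally, let $L$ be the compositum of $\Q(\zeta_M)$ with the fields given by Lemma \ref{lem:frob} for $b(\ell^3)$ and for $b'(\ell)$. Suppose that $\Frob_\ell$ is conjugate to $\Frob_{\ell_0}$ in $\Gal(L/\Q)$. Then $\ell\equiv\ell_0\pmod M$, and \eqref{eqn:sigma} shows that $\Sigma(\ell)\equiv\Sigma(\ell_0)\pmod R$. By \eqref{eqn:seed}, some term of $\Sigma(\ell)$ is non-zero modulo $R$.
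\end{proof}

\subsection{Avoiding Finitely Many Fields}
Different pairs $(\ell,u)$ can give the same field $\Q(\sqrt{\ell^3-27u^2})$. To obtain new fields we use the fact that $L$ is unramified outside $S$. The \emph{squarefree part} of $n\geq1$ is the squarefree integer $d$ for which $n/d$ is a square.

\begin{lemma}[Avoidance Lemma]\label{lem:avoid}
Keep the hypotheses of Lemma \ref{lem:prop}. Let $d_1,\dots,d_s$ be distinct squarefree integers greater than $1$, congruent to $1$ modulo $4$, and divisible by no prime of $S$. Suppose that either all the $d_i$ are prime, or $\ell_0\equiv2\pmod3$. Then there are a prime $\ell\equiv\ell_0\pmod M$ and an integer $u$ satisfying \eqref{eqn:output}, such that $\ell^3-27u^2$ is positive and its squarefree part is none of the $d_i$.
\end{lemma}
\begin{proof}
Let $L$ be the field in Lemma \ref{lem:prop}, enlarged if necessary to contain $\zeta_3$. The field $K=\Q(\sqrt{d_1},\dots,\sqrt{d_s})$ is unramified at the primes of $S$. Thus $K\cap L$ is unramified at every prime, and $K\cap L=\Q$.

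Put $e=\leg{-3}{\ell_0}$. There is an element $\tau\in\Gal(K/\Q)$ with $\tau\sqrt{d_i}=-e\sqrt{d_i}$ for all $i$. Indeed, if the $d_i$ are distinct primes then every choice of signs occurs, and if $\ell_0\equiv2\pmod3$ then $e=-1$ and we take $\tau=1$.

By the Chebotarev density theorem there is a prime $\ell\notin S$, dividing no $d_i$, whose Frobenius is conjugate to $\Frob_{\ell_0}$ on $L$ and equals $\tau$ on $K$. Let $u$ be given by Lemma \ref{lem:prop}, and put $n=\ell^3-27u^2$. Then $\ell\nmid n$ and $c(n)\ne0$, so $n>0$. The squarefree part $d$ of $n$ satisfies
$$\leg d\ell=\leg{-27u^2}\ell=e,$$
whereas $\leg{d_i}\ell=-e$ for every $i$.
\end{proof}

\section{Totally Real Cubic Fields}\label{sec:cubic}
In this section we apply Lemma \ref{lem:avoid} to two test forms. Throughout we take $S=\{2,3,7\}$, and we write
$$P_{\ell,u}(X)=X^3-\ell X-2u.$$

\subsection{Basics on the Family}
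The following lemma is a version of the construction in \cite{Hon68}.

\begin{lemma}\label{lem:family}
Let $\ell\equiv1\pmod4$ be a prime, and let $u$ be an even integer with $\ell\nmid u$. Suppose that $n=\ell^3-27u^2$ is positive and that $P_{\ell,u}$ is irreducible over $\Q$. Let $F$ be the cubic field it defines, and let $d$ be the squarefree part of $n$. Then:
\begin{enumerate}
\item $F$ is totally real, $d>1$, $d\equiv1\pmod4$ and $\Disc(F)=d$;
\item $3\mid h(d)$;
\item if $n\equiv1\pmod8$, then $2$ splits completely in $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
The discriminant of $P_{\ell,u}$ is $4n>0$, so $F$ is totally real. We have $n\equiv1\pmod 4$, hence $d\equiv1\pmod4$.

Suppose that a prime $s$ is totally ramified in $F$. Then $P_{\ell,u}\equiv(X-a)^3\pmod s$ for some integer $a$. Comparing coefficients gives
$$3a\equiv0,\qquad 3a^2\equiv-\ell,\qquad a^3\equiv2u\pmod s.$$
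The first two congruences give $s=\ell$. Then $a\equiv0$, and so $\ell\mid u$, a contradiction. Therefore no inertia group of the Galois closure $\tilde F/\Q$ contains a $3$-cycle.

If $F$ were cyclic it would now be unramified everywhere, which is impossible. So $\Gal(\tilde F/\Q)=S_3$ and $d>1$, and $\tilde F/\Q(\sqrt d)$ is an unramified cyclic cubic extension. This proves (2). By Hasse's formula \cite{Has30}, $\Disc(F)$ is $d$ times the square of the conductor of this extension, which completes (1).

For (3), note that $P_{\ell,u}\equiv X(X+1)^2\pmod2$. By Hensel's lemma $P_{\ell,u}$ has a root in $\Z_2$. Its discriminant $4n$ is a square in $\Q_2$, so it splits over $\Q_2$.
\end{proof}

\subsection{Prime Discriminant with $2$ Split}
\begin{lemma}\label{lem:test2}
There is a test form $\sum c(n)q^n$ for $(S,2)$ such that $c(2089)$ is odd, and such that the squarefree part of $n$ is prime whenever $c(n)$ is odd.
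\end{lemma}
\begin{proof}
The series $\sum_{n\text{ odd}}\sigma(n)q^n$ lies in $M_2(\Gamma_1(4))$. Hence
$$E=\sum a(n)q^n=\sum_{n\text{ odd},\ \leg n7=-1}\frac{\sigma(n)}2\,q^n$$
lies in $M_2(\Gamma_1(196))$. For an odd prime $s$, the number $\sigma(s^j)$ is even exactly when $j$ is odd. Every $n$ in the sum is odd and is not a square, so $a(n)\in\Z$. If $a(n)$ is odd, then exactly one prime divides $n$ to an odd power.

Put $\sum c(n)q^n=E\cdot\sum_{t\in\Z}q^{t^2}$. This form lies in $M_{5/2}(\Gamma_1(196))$, and $c(n)\equiv a(n)\pmod2$ for all $n$. For a prime $\ell\notin S$ not dividing $m$ we have $a(\ell^2m)=(1+\ell+\ell^2)a(m)$. So \eqref{eqn:rec} holds with $\lambda_{\pm1}=1$.

Finally, $2089$ is prime and is congruent to the non-residue $3$ modulo $7$. Therefore $a(2089)=1045$ is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Let $p_1,\dots,p_s$ be any distinct primes congruent to $1$ modulo $8$. It suffices to find a prime with the required properties outside this list. We apply Lemma \ref{lem:avoid} to the form of Lemma \ref{lem:test2}, with
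$$(\ell_0,u_0)=(13,2),\qquad M=168,\qquad d_i=p_i.$$
This is allowed because $13^3-27\cdot2^2=2089$. We obtain a pair $(\ell,u)\equiv(13,2)\pmod{168}$ with $\ell\nmid u$, such that $n=\ell^3-27u^2$ is positive and its squarefree part is a prime $p$ different from all the $p_i$.

We have $\ell\equiv1\pmod4$ and $u$ is even. Moreover $P_{\ell,u}\equiv X^3-X-1\pmod3$, which is irreducible. Finally $n\equiv2089\equiv1\pmod8$, and so $p\equiv1\pmod 8$. By Lemma \ref{lem:family}, the polynomial $P_{\ell,u}$ defines a totally real cubic field of discriminant $p$ in which $2$ splits completely.
\end{proof}

\subsection{Class Number Exactly Divisible by $3$}
We recall Cohen's Eisenstein series \cite{Coh75}. Put $H(0)=\zeta(-11)$, and $H(n)=0$ for $n\equiv2,3\pmod4$. If $n=Dz^2>0$, where $D$ is a fundamental discriminant or $1$, put
\begin{equation}\label{eqn:cohen}
H(n)=L(-5,\chi_D)\sum_{t\mid z}\mu(t)\chi_D(t)\,t^5\sigma_{11}(z/t).
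\end{equation}
Cohen proved that $\sum H(n)q^n$ is a modular form of weight $13/2$ on $\Gamma_0(4)$.

\begin{lemma}\label{lem:Lvalue}
Let $D>1$ be a fundamental discriminant with $D\equiv2\pmod3$, and put
$$\nu(D)=v_3(h(D))+v_3(\log_3\varepsilon_D)-1.$$
Then $\nu(D)\ge v_3(h(D))$. The number $L(-5,\chi_D)$ lies in $\Z_{(3)}$, and it is divisible by $9$ if and only if $\nu(D)\ge2$.
\end{lemma}
\begin{proof}
The field $\Q_3(\sqrt D)$ is unramified over $\Q_3$, so the $3$-adic logarithm of a unit has valuation at least $1$. This gives the inequality.

By \cite[Theorem 5.12]{Was97}, the Kubota--Leopoldt function has an expansion $L_3(s,\chi_D)=\sum_{i\ge0}a_i(s-1)^i$ with $a_0\in\Z_3$ and $a_i\in3\Z_3$ for $i\ge1$. Since $\chi_D(3)=-1$, the interpolation formula gives
$$(1+3^5)L(-5,\chi_D)=L_3(-5,\chi_D)\equiv L_3(1,\chi_D)\pmod9.$$
The $3$-adic class number formula \cite[Theorem 5.24]{Was97} reads
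$$L_3(1,\chi_D)=\pm\frac43\cdot\frac{2h(D)\log_3\varepsilon_D}{\sqrt D},$$
and this number has valuation $\nu(D)$.
\end{proof}

\begin{lemma}\label{lem:test9}
There is a test form $\sum c(n)q^n$ for $(S,9)$ such that $c(2213)\not\equiv0\pmod9$, and such that the class number of $\Q(\sqrt n)$ is not divisible by $9$ whenever $c(n)\not\equiv0\pmod9$.
\end{lemma}
\begin{proof}
Put $c(n)=H(n)$ if $n\equiv2\pmod3$, and $c(n)=0$ otherwise. This defines a form in $M_{13/2}(\Gamma_1(36))$. If $n=Dz^2\equiv2\pmod3$, then $D\equiv2\pmod3$, and $H(n)$ is an integer multiple of $L(-5,\chi_D)$. By Lemma \ref{lem:Lvalue} we have $c(n)\in\Z_{(3)}$, and $9\mid h(D)$ implies $9\mid c(n)$. The sum in \eqref{eqn:cohen} is multiplicative in $z$, so \eqref{eqn:rec} holds with $\lambda_e(X)=1-eX^5+X^{11}$.

The number $2213$ is a prime congruent to $1$ modulo $4$ and to $2$ modulo $3$. So $c(2213)=L(-5,\chi_{2213})$, and it remains to prove that $\nu(2213)\le1$.

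Since $2213=47^2+4$, the fundamental unit is $\varepsilon=(47+\sqrt{2213})/2$. Its square has norm $1$ and trace $2211=3\cdot11\cdot67$. Hence $-\varepsilon^4=1-2211\varepsilon^2$, and $v_3(\log_3\varepsilon)=1$.

The Minkowski bound for $\Q(\sqrt{2213})$ is less than $24$. The primes $2,3,5,11,17,23$ are inert, and $7,13,19$ split. So every ideal class contains either the unit ideal or one of the six primes above $7,13,19$. Therefore $h(2213)\le7$, and $\nu(2213)=v_3(h(2213))\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Let $d_1,\dots,d_s$ be any distinct squarefree integers greater than $1$, congruent to $1$ modulo $4$ and prime to $42$. We find another such integer $d$ with $v_3(h(d))=1$. We apply Lemma \ref{lem:avoid} to the form of Lemma \ref{lem:test9}, with
$$(\ell_0,u_0)=(17,10),\qquad M=84.$$
This is allowed because $17^3-27\cdot10^2=2213$ and $17\equiv2\pmod3$. We obtain a pair $(\ell,u)\equiv(17,10)\pmod{84}$ with $\ell\nmid u$, such that $n=\ell^3-27u^2$ is positive. Its squarefree part $d$ is none of the $d_i$, and $9\nmid h(d)$.

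Since $n\equiv2213\pmod{84}$, the integer $d$ is prime to $42$. We have $\ell\equiv1\pmod4$ and $u$ is even. Moreover $P_{\ell,u}\equiv X^3-3X+1\pmod7$, which has no root modulo $7$. By Lemma \ref{lem:family} we get $d>1$, $d\equiv1\pmod4$ and $3\mid h(d)$.
\end{proof}

\section{Multiplicities in $J_0(p)$}\label{sec:main}
In this section $p$ is a prime as in Theorem \ref{thm:cubic}, and $F$ is a cubic field of discriminant $p$ in which $2$ splits completely. Its Galois closure gives a surjective representation
$$\rho:\Gal(\overline\Q/\Q)\to S_3\cong\GL_2(\F_2).$$
It is absolutely irreducible and dihedral, it has trivial determinant and conductor $p$, and it is trivial on the decomposition groups at $2$. For primes $\ell\nmid2p$, let $a_\ell\in\{0,1\}$ represent $\tr\rho(\Frob_\ell)$. Let $I\subset\T$ be the ideal generated by $2$ and all the $T_\ell-a_\ell$ with $\ell\nmid2p$.

The argument below is that of Wiese \cite{Wie07}. We give the details in the form needed for $J_0(p)$.

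\subsection{Two Forms of Weight Two}
We use the following special case of a theorem of Wiese.

\begin{theorem}[\cite{Wie04}]\label{thm:wiese}
An irreducible dihedral representation $\Gal(\overline\Q/\Q)\to\GL_2(\overline\F_2)$ that is unramified at $2$, has conductor $N$ and has trivial determinant arises from a Katz cuspidal eigenform over $\overline\F_2$ of weight $1$, level $\Gamma_1(N)$ and trivial character.
\end{theorem}

Katz cusp forms of weight $2$ on $\Gamma_1(p)$ over $\overline\F_2$ are the regular differentials on $X_1(p)_{\overline\F_2}$. The next lemma descends them to $X_0(p)$.

\begin{lemma}\label{lem:descent}
A regular differential on $X_1(p)_{\overline\F_2}$ that is fixed by the diamond operators is the pullback of a regular differential on $X_0(p)_{\overline\F_2}$.
\end{lemma}
\begin{proof}
The covering $X_1(p)\to X_0(p)$ is Galois with cyclic group $(\Z/p\Z)^\times/\pm1$. So the differential is the pullback of a meromorphic differential $\eta$. At a point with ramification index $e$ and different exponent $\delta$, we have $e\cdot\ord(\eta)+\delta\ge0$. Hence $\eta$ is regular wherever the covering is at most tamely ramified.

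The covering is unramified at the cusps. At a point $(E,C)$, with $C\subset E$ of order $p$, the inertia group is $\Aut(E,C)/\pm1$. It is trivial unless $E$ is the supersingular curve, for which $\Aut(E)=\SL_2(\F_3)$. In that case it is a cyclic subgroup of $A_4$. So the ramification is wild only if $e=2$ and $C$ is stable under an automorphism of order $4$.

All automorphisms of order $4$ are conjugate. Each of them has at most two stable lines in $E[p]$, and these are exchanged by an automorphism that anticommutes with it. So there is at most one wild branch point.

The completed local ring of $X_1(p)$ above that point is the universal deformation ring of $E$ in characteristic $2$. This is also the completed local ring of $X(3)_{\overline\F_2}\cong\mathbb P^1$ at its supersingular point, compatibly with the action of $\Aut(E)$. Every involution of $\mathbb P^1$ in characteristic $2$ is conjugate to $t\mapsto t+1$, whose different exponent at the fixed point is $2$. Thus $\delta=2$, and $\eta$ has at most one pole, which is simple. By the residue theorem $\eta$ is regular.
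\end{proof}

\begin{lemma}\label{lem:ideal}
There is a maximal ideal $\m\supset I$ of $\T$ such that the image of $T_2$ in $\T_\m/I\T_\m$ is a unit different from $1$.
\end{lemma}
\begin{proof}
Consider the Katz cusp forms over $\overline\F_2$ of weight $1$, level $\Gamma_1(p)$ and trivial character on which $T_\ell=a_\ell$ for all $\ell\nmid2p$. This space is non-zero by Theorem \ref{thm:wiese}. It is stable under $T_2$, which acts in weight $1$ as $U+V$, where
$$U\sum b_nq^n=\sum b_{2n}q^n,\qquad V\sum b_nq^n=\sum b_nq^{2n};$$
see \cite[section 4]{Gro90}. Let $g$ be an eigenvector of $T_2$ in this space, with eigenvalue $\alpha$.

Let $f_1$ be the product of $g$ and the Hasse invariant, and let $f_2=Vg$. These are Katz cusp forms of weight $2$ and trivial character, with $q$-expansions $g(q)$ and $g(q^2)$. They are linearly independent, since they vanish to different orders at $q=0$. By Lemma \ref{lem:descent} they lie in the $\T$-module $H^0(X_0(p)_{\overline\F_2},\Omega^1)$, and their $q$-expansions show that they are killed by $I$.

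In weight $2$ and characteristic $2$ the operator $T_2$ acts as $U$. Therefore
$$T_2f_1=\alpha f_1+f_2,\qquad T_2f_2=f_1.$$
So $T_2$ is invertible on the span of $f_1$ and $f_2$, and it is not the identity there. Hence $T_2^j(T_2-1)\ne0$ in the finite ring $\T/I$ for every $j\geq1$. It follows that in some local factor of $\T/I$ the element $T_2$ is neither nilpotent nor equal to $1$.
\end{proof}

\subsection{Proof of the Main Theorem}
Let $\m$ be as in Lemma \ref{lem:ideal}, and let $\mathcal H$ be the $\m$-component of the $2$-adic Tate module of $J_0(p)$. Write $Y^\vee=\Hom_{\Z_2}(Y,\Z_2)$. The ring $\T_\m$ is Gorenstein if and only if $\T_\m^\vee\cong\T_\m$. We use the following standard facts, see \cite[Chapter II]{Maz77}, and also \cite[section 12]{Gro90} and \cite{Wie07}.
\begin{enumerate}
\item[(a)] The module $\mathcal H\otimes\Q$ is free of rank $2$ over $\T_\m\otimes\Q$. For $\ell\nmid2p$, the element $\Frob_\ell$ acts on it with trace $T_\ell$ and determinant $\ell$.
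\item[(b)] The Weil pairing gives an isomorphism of $\T_\m$-modules $\mathcal H\cong\mathcal H^\vee$. In particular $J_0(p)[\m]$ and $\mathcal H/\m\mathcal H$ have the same dimension.
\item[(c)] Since $T_2\notin\m$, reduction modulo $2$ gives an exact sequence of $\T_\m$-modules
\begin{equation}\label{eqn:ordinary}
0\longrightarrow\T_\m\longrightarrow\mathcal H\longrightarrow\T_\m^\vee\longrightarrow0,
\end{equation}
which is stable under a decomposition group $D_2$ at $2$. The quotient is unramified, and $\Frob_2$ acts on it as the unit root of $X^2-T_2X+2$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:cubic} there are infinitely many primes $p\equiv1\pmod8$ to which this section applies. We show that $\m$ has the two required properties.

Suppose that $\T_\m$ is Gorenstein. By \eqref{eqn:ordinary}, the module $\mathcal H$ is then free of rank $2$ over $\T_\m$. Put $A=\T_\m/I\T_\m$, which is a finite local $\F_2$-algebra. By (a) and the Chebotarev density theorem, the Galois representation on $\mathcal H/I\mathcal H\cong A^2$ has the same characteristic polynomials as $\rho\otimes_{\F_2}A$.

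By Carayol's theorem \cite[Th\'eor\`eme 1]{Car94}, a representation over a complete local ring with absolutely irreducible reduction is determined by its trace. So $\mathcal H/I\mathcal H\cong\rho\otimes_{\F_2}A$, and $D_2$ acts trivially on it. Hence $D_2$ also acts trivially on its quotient $\T_\m^\vee/I\T_\m^\vee\cong A$.

On the other hand $2=0$ in $A$, so by (c) the element $\Frob_2$ acts on this quotient as multiplication by $T_2$. Therefore $T_2=1$ in $A$, contrary to Lemma \ref{lem:ideal}. Thus $\T_\m$ is not Gorenstein.

Suppose now that $\dim_{\T/\m}J_0(p)[\m]\le2$. By (b) and Nakayama's lemma there is a surjection $\T_\m^2\to\mathcal H$. Both sides are free over $\Z_2$ of the same rank by (a), so it is an isomorphism. Then (b) gives $(\T_\m^\vee)^2\cong\T_\m^2$. So $\T_\m^\vee$ is projective, hence free of rank one, over the local ring $\T_\m$. This would make $\T_\m$ Gorenstein, which we have just excluded.
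\end{proof}

\subsection{Discussion on Density and Signature}
The primes $\ell$ in Lemma \ref{lem:prop} have positive density, but many of them can lead to the same level $p$. Heuristics of Cohen--Lenstra type suggest that the primes in Theorem \ref{thm:main} and the fields in Theorem \ref{thm:class} also have positive density. We do not prove this.

The sum $\Sigma(\ell)$ is finite because $\ell^3-27u^2$ is positive for only finitely many $u$. This is why our cubic fields are totally real. Kilford's other two levels, $431$ and $503$, come from cubic fields of negative discriminant, and they cannot serve as starting points for the Propagation Lemma.

\begin{thebibliography}{Maz77}
\bibitem[BF99]{BF99} K. Belabas and \'E. Fouvry, Sur le $3$-rang des corps quadratiques de discriminant premier ou presque premier, \emph{Duke Math. J.} 98 (1999).

\bibitem[Buz01]{Buz01} K. Buzzard, A mod $\ell$ multiplicity one result, appendix to K. Ribet and W. Stein, Lectures on Serre's conjectures, in \emph{Arithmetic Algebraic Geometry}, IAS/Park City Math. Ser. 9, 2001.

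\bibitem[Car94]{Car94} H. Carayol, Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet, \emph{Contemp. Math.} 165 (1994).

\bibitem[Coh75]{Coh75} H. Cohen, Sums involving the values at negative integers of $L$-functions of quadratic characters, \emph{Math. Ann.} 217 (1975).

\bibitem[CL84]{CL84} H. Cohen and H. W. Lenstra, Jr., Heuristics on class groups of number fields, Lecture Notes in Math. 1068, Springer, 1984.

\bibitem[DH71]{DH71} H. Davenport and H. Heilbronn, On the density of discriminants of cubic fields II, \emph{Proc. Roy. Soc. London Ser. A} 322 (1971).

\bibitem[DS74]{DS74} P. Deligne and J.-P. Serre, Formes modulaires de poids $1$, \emph{Ann. Sci. \'Ecole Norm. Sup.} (4) 7 (1974).

\bibitem[Dic20]{Dic20} L. E. Dickson, \emph{History of the Theory of Numbers}, Vols. I and II, Carnegie Institution of Washington, 1919--1920.

\bibitem[Gro90]{Gro90} B. H. Gross, A tameness criterion for Galois representations associated to modular forms (mod $p$), \emph{Duke Math. J.} 61 (1990).

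\bibitem[Har74]{Har74} P. Hartung, Proof of the existence of infinitely many imaginary quadratic fields whose class number is not divisible by $3$, \emph{J. Number Theory} 6 (1974).

\bibitem[Has30]{Has30} H. Hasse, Arithmetische Theorie der kubischen Zahlk\"orper auf klassenk\"orpertheoretischer Grundlage, \emph{Math. Z.} 31 (1930).

\bibitem[Hon68]{Hon68} T. Honda, On real quadratic fields whose class numbers are multiples of $3$, \emph{J. Reine Angew. Math.} 233 (1968).

\bibitem[Kil02]{Kil02} L. J. P. Kilford, Some non-Gorenstein Hecke algebras attached to spaces of modular forms, \emph{J. Number Theory} 97 (2002).

\bibitem[KW08]{KW08} L. J. P. Kilford and G. Wiese, On the failure of the Gorenstein property for Hecke algebras of prime weight, \emph{Experiment. Math.} 17 (2008).

\bibitem[Maz77]{Maz77} B. Mazur, Modular curves and the Eisenstein ideal, \emph{Publ. Math. IH\'ES} 47 (1977).

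\bibitem[Ono99]{Ono99} K. Ono, Indivisibility of class numbers of real quadratic fields, \emph{Compositio Math.} 119 (1999).

\bibitem[OS98]{OS98} K. Ono and C. Skinner, Non-vanishing of quadratic twists of modular $L$-functions, \emph{Invent. Math.} 134 (1998).

\bibitem[Ser76]{Ser76} J.-P. Serre, Divisibilit\'e de certaines fonctions arithm\'etiques, \emph{Enseign. Math.} 22 (1976).

\bibitem[SS77]{SS77} J.-P. Serre and H. M. Stark, Modular forms of weight $1/2$, Lecture Notes in Math. 627, Springer, 1977.

\bibitem[Shi73]{Shi73} G. Shimura, On modular forms of half integral weight, \emph{Ann. of Math.} 97 (1973).

\bibitem[TT20]{TT20} T. Taniguchi and F. Thorne, Levels of distribution for sieve problems in prehomogeneous vector spaces, \emph{Math. Ann.} 376 (2020).

\bibitem[Was97]{Was97} L. C. Washington, \emph{Introduction to Cyclotomic Fields}, 2nd ed., Springer, 1997.

\bibitem[Wie04]{Wie04} G. Wiese, Dihedral Galois representations and Katz modular forms, \emph{Doc. Math.} 9 (2004).

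\bibitem[Wie07]{Wie07} G. Wiese, Multiplicities of Galois representations of weight one, with an appendix by N. Naumann, \emph{Algebra Number Theory} 1 (2007).
\end{thebibliography}
\end{document}
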